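\documentclass{amsart}
\usepackage[margin=1.3in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\bpi}{\boldsymbol{\pi}}
\newcommand{\reg}{\mathrm{reg}}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Irr}{Irr}
\DeclareMathOperator{\Cl}{Cl}
\DeclareMathOperator{\Tr}{Tr}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{displaytheorem}{Theorem}
\renewcommand{\thedisplaytheorem}{\Alph{displaytheorem}}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
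\numberwithin{equation}{section}

\title{Characterization of $p$-adic fields by Harish-Chandra characters}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a $p$-adic field $F$ is determined by the character table of $\GL_n(F)$, or of any split reductive group over $F$, provided that the rank is large enough. The bound on the rank is explicit and depends only on $p$ and on the $p$-part of the ramification index of $F$. This answers, for characters and in large rank, Karemaker's question of how far the representation theory of a $p$-adic group determines its base field. When $n$ is sufficiently divisible, the values of discrete series characters on elliptic elements already suffice. Along the way, we show that the character table of an arbitrary reductive $p$-adic group determines the linear structure of its Cartan subalgebras, their Weyl groups, and the absolute value of the Weyl discriminant.
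\end{abstract}

\maketitle

\section{Introduction}

How much does the representation theory of a $p$-adic group remember about the field $F$ over which the group is defined? On the Galois side, the corresponding question is well understood. The absolute Galois group does not determine $F$ \cite{Yam76,JR79}, but Mochizuki proved that it does so once it is equipped with its ramification filtration \cite{Moc97}.

The automorphic question was raised by Karemaker \cite[Sections 1 and 5]{Kar16}, following her work with Cornelissen on adelic groups \cite{CK17}. She established two extremes. The category of smooth representations of $\GL_2(F)$ is independent of $F$ (for $n>2$, see \cite{Rep26}). On the other hand, the Hecke algebra of $\GL_n(F)$ together with its $L^1$-norm determines the group itself, and hence $F$. She asked what this analytic condition means for representations, and how it relates to the ramification filtration. Other comparison theorems show how much can be shared by different fields: Hecke algebras of a fixed level agree over sufficiently close fields \cite{Kaz86}, and stacks of Langlands parameters agree over fields with isomorphic Galois groups \cite{Jos26}.

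We study the classical invariant lying between the two extremes, the character table. For connected compact Lie groups and connected reductive algebraic groups, the analogous invariant determines the group \cite{Han93,KLV14}. Let $G$ be a connected reductive group over $F$, which we identify with its group of $F$-points. Write $\Irr(G)$ for the set of classes of irreducible smooth complex representations, and $\Theta_\pi$ for the Harish-Chandra character of $\pi$. Let $\Cl(G)$ be the space of conjugacy classes in $G_{\reg}\cup\{1\}$, with the quotient topology, where $G_{\reg}$ is the regular semisimple locus.

\begin{defn}\label{def:table}
An \emph{isomorphism of character tables} from $G$ to $G'$ consists of a bijection $\alpha\colon\Irr(G)\to\Irr(G')$ and a homeomorphism $\beta\colon\Cl(G)\to\Cl(G')$ with $\beta(1)=1$, such that
\[
\Theta_{\alpha(\pi)}(\beta(\gamma))=\Theta_\pi(\gamma)\qquad\text{for all $\pi\in\Irr(G)$ and all regular semisimple $\gamma$.}
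\]
\end{defn}

No compatibility with multiplication, measures, depth or parabolic induction is imposed. Let $p$ be the residue characteristic of $F$, and let $e_p$ be the largest power of $p$ dividing the ramification index of $F/\Q_p$. Our main result is the following.

\begin{displaytheorem}\label{thm:A}
Let $G$ and $G'$ be split connected reductive groups over $p$-adic fields $F$ and $F'$. Assume that their character tables are isomorphic and that $G$ has a Levi subgroup of type $A_{n-1}$.
\begin{enumerate}
\item If $k\geq2$ and $n\geq 2p^{2k+18}$, then the rings $\cO_F/p^k\cO_F$ and $\cO_{F'}/p^k\cO_{F'}$ are isomorphic.
\item If $n\geq 2p^{24}e_p^2$, then $F\cong F'$.
\end{enumerate}
\end{displaytheorem}

The proof also shows that $G$ and $G'$ have isomorphic Weyl groups. Thus, for $n\geq 2p^{24}e_p^2$, the group $\GL_n(F)$ is distinguished by its character table from every other group $\GL_{n'}(F')$. The bound does not involve the degree of $F$. In particular, a single $n$ works for all tamely ramified extensions of $\Q_p$.

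When $n$ is sufficiently divisible, a small part of the table is enough, and no topological condition is needed.

\begin{displaytheorem}\label{thm:B}
Suppose that there are bijections between the essentially square-integrable representations of $\GL_n(F)$ and $\GL_n(F')$, and between their regular elliptic conjugacy classes, under which character values agree.
\begin{enumerate}
\item If $k\geq2$ and $2p^{2k+18}$ divides $n$, then $\cO_F/p^k\cO_F\cong\cO_{F'}/p^k\cO_{F'}$.
\item If $2p^{24}e_p^2$ divides $n$, then $F\cong F'$.
\end{enumerate}
\end{displaytheorem}

\subsection{Outline: results and methods}

The paper has three parts. Part \ref{part:char} concerns arbitrary reductive groups. For a Cartan subalgebra $\ft$ of the Lie algebra of $G$, put $W(\ft)=N_G(\ft)/Z_G(\ft)$, and let $D$ denote the Weyl discriminant.

\begin{displaytheorem}\label{thm:C}
Let $(\alpha,\beta)$ be an isomorphism between the character tables of nontrivial connected reductive groups $G$ and $G'$ over $p$-adic fields. Then the two fields have the same residue characteristic $p$. For each Cartan subalgebra $\ft\subset\fg$, there are a Cartan subalgebra $\ft'\subset\fg'$ and a $\Q_p$-linear isomorphism $\Phi\colon\ft\to\ft'$ such that:
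\begin{enumerate}
\item[(a)] $\beta(\exp Y)$ is the class of $\exp\Phi Y$ for all regular $Y\in\ft$ near $0$;
\item[(b)] $\Phi\, W(\ft)\,\Phi^{-1}=W(\ft')$;
\item[(c)] $|D'(\Phi Y)|=c\,|D(Y)|$ for all $Y\in\ft$, where $c>0$ is a constant.
\end{enumerate}
\end{displaytheorem}

On suitable regular elements, suitable characters are weighted sums of characters of a torus, and one summand can be isolated by letting the element move in its torus. Henniart \cite{Hen92}, Lusztig \cite{Lus20} and Chan--Oi \cite{CO23} use this technique to recognize representations of a given group. Here the group is unknown, the tori that matter are wildly ramified, and we have no information about $\alpha(\pi)$. We therefore replace explicit character formulas by an asymptotic one (Proposition \ref{prop:formula}), which holds in every residue characteristic. It comes from Howe's orbit method \cite{How77} and stationary phase, and it is a counterpart of Waldspurger's formula for Fourier transforms of orbital integrals \cite[Section VIII]{Wal95}. To move the element on both sides at once, we use the Galois action on character values.

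Theorem \ref{thm:C} recovers field extensions $E/F$ only as normed additive Galois modules. In Part \ref{part:Galois} we show that one such module already remembers multiplication in $F$ to high precision.

\begin{displaytheorem}\label{thm:D}
Let $k\geq1$. There is a totally ramified abelian extension $E/F$, of degree dividing $p^{2k+18}$, such that every $\Z_p[\Gal(E/F)]$-linear endomorphism $A$ of $\cO_E$ satisfies
\[
A(y)\equiv y\,A(1)\pmod{p^k\cO_F}\qquad\text{for all $y\in\cO_F$.}
\]
\end{displaytheorem}

The idea of recovering a field from an additive Galois module by Hodge--Tate theory is Mochizuki's \cite{Moc97}. Theorem \ref{thm:D} is a quantitative version at finite level, obtained with Ax's inequality \cite{Ax70}. In Part \ref{part:fields} we combine Theorems \ref{thm:C} and \ref{thm:D}. The Weyl discriminant supplies the valuation on $E$, and so takes over the role of the ramification filtration.

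\subsection{Limitations}

Our bounds are large, and we have not tried to optimize them. The argument relies on wildly ramified tori, so it does not recover the field when $p$ is prime to the order of the Weyl group. We make no claim about the field in small rank. We do not recover the isogeny type of $G$, nor do we distinguish type $B$ from type $C$. Finally, we prove that $F$ and $F'$ are isomorphic, but not that a given isomorphism of tables is induced by an isomorphism of fields.

\section{Notation and conventions}

A \emph{$p$-adic field} is a finite extension of some $\Q_p$. We write $\cO_F$ for its ring of integers and $\Gamma_F$ for its absolute Galois group. The valuation $v$ and the absolute value $|\cdot|$ on $\C_p$ are normalized by $v(p)=1$ and $|p|=p^{-1}$. We fix a character $\psi\colon\Q_p\to\C^\times$ with kernel $\Z_p$.

By Weil restriction, we regard $G$ and its Lie algebra $\fg$ as defined over $\Q_p$. Roots, weights and linear maps refer to this structure. We write $gX$ for the adjoint action, and \emph{regular} means regular semisimple. The Weyl discriminant $D$ is the invariant polynomial whose restriction to each Cartan subalgebra is the product of the roots. The group $W(\ft)$ acts freely on $\ft_{\reg}$. The space $\fg_{\reg}/G$ is a finite disjoint union of open subspaces $\ft_{\reg}/W(\ft)$, so it is Hausdorff.

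We fix a faithful algebraic representation $G\subset\GL_N(\Q_p)$. Let $\|X\|$ be the largest absolute value of an entry of $X$, and put $\langle X,Y\rangle=\mathrm{tr}(XY)$. This form is invariant and nondegenerate on $\fg$ and on every Cartan subalgebra. For a lattice $L\subset\fg$, put $L^\perp=\{X\in\fg\mid\langle X,L\rangle\subset\Z_p\}$. On the set of elements of $\fg$ whose eigenvalues have valuation at least $2$, the exponential is an equivariant homeomorphism onto an open subset of $G$, and it preserves regularity. Objects attached to $G'$ are marked with a prime.

We fix a nonprincipal ultrafilter on the positive integers. \emph{All limits of sequences, and the phrase ``almost all $m$'', refer to this ultrafilter.} Thus a sequence in $\fg$ either converges or tends to infinity in norm.

\part{Characters near the identity}\label{part:char}

\section{An asymptotic character formula}

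\subsection{Parameters of $K$-types}

Put $L_0=\fg\cap p^2M_N(\Z_p)$, $K=\exp L_0$ and $L=pL_0$. Then $K$ and $\exp L$ are uniform pro-$p$ groups, $K$ preserves $\|\cdot\|$, and $\exp$ matches Haar measures. Give $K$ volume one, and define
\[
I(X,Y)=\int_K\psi(\langle kX,Y\rangle)\,dk.
\]
We use the orbit method in the following form, which is valid for every $p$ (\cite{How77}; see also \cite[Section 17]{HC99} and \cite[Section 2]{BS08}). For each irreducible character $\chi$ of $K$, there is $X\in\fg$ such that
\begin{equation}\label{eq:Kirillov}
\chi(\exp Y)=\chi(1)\,I(X,Y)\qquad\text{for all $Y\in L$,}
\end{equation}
and every $X\in\fg$ arises from some $\chi$. We call $X$ a \emph{parameter} of $\chi$. The parameters of $\chi$ form the set $KX+L^\perp$.

For $\pi\in\Irr(G)$, let $\Sigma(\pi)$ be the set of parameters of the irreducible constituents of $\pi|_K$, which we call the $K$-types of $\pi$. Every $X\in\fg$ belongs to some $\Sigma(\pi)$. Indeed, the representation of $G$ compactly induced from $\chi$ is finitely generated, so it has an irreducible quotient, and this quotient contains $\chi$.

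The next lemma is Howe's intertwining criterion.

\begin{lem}\label{lem:intertwine}
If $X_1,X_2\in\Sigma(\pi)$, then some element of $X_1+L^\perp$ is $G$-conjugate to an element of $X_2+L^\perp$.
\end{lem}

\begin{proof}
Let $\chi_1,\chi_2$ be corresponding $K$-types. Since $\pi$ is irreducible, there is $g\in G$ such that $\chi_1$ and ${}^g\chi_2$ have a common constituent on $K\cap gKg^{-1}$. Hence they are not orthogonal on the subgroup $\exp(L\cap gL)$. By \eqref{eq:Kirillov}, there are $k_1,k_2\in K$ with
\[
k_1X_1-gk_2X_2\in(L\cap gL)^\perp=L^\perp+gL^\perp.
\]
As $L^\perp$ is $K$-stable, the lemma follows.
\end{proof}

\begin{lem}\label{lem:localize}
There is a constant $C$ with the following property. For $X\in\fg$ and $Y\in L$, there is a compact open subset $K(X,Y)\subset K$ such that
\[
I(X,aY)=\int_{K(X,Y)}\psi(a\langle kX,Y\rangle)\,dk\qquad\text{for all $a\in\Z_p^\times$,}
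\]
and such that each element $Z=kX$ with $k\in K(X,Y)$ satisfies
\begin{equation}\label{eq:stationary}
\|[Z,Y]\|\leq C\max(1,\|Z\|)^{1/2}.
\end{equation}
\end{lem}

\begin{proof}
Let $r\geq0$ be the least integer with $\|X\|\leq p^{2r}$, and put $K_r=\exp(p^rL_0)$. For $u\in p^rL_0$ and $Z\in KX$, the exponential series gives
\[
\langle\exp(u)Z,Y\rangle\equiv\langle Z,Y\rangle+\langle u,[Z,Y]\rangle\pmod{\Z_p}.
\]
Thus the coset $K_rk$ contributes zero to $I(X,aY)$ unless $[kX,Y]\in p^{-r}L_0^\perp$. This condition does not involve $a$. Let $K(X,Y)$ be the union of the cosets all of whose elements satisfy it. Since $p^r\leq p\max(1,\|X\|)^{1/2}$, we obtain \eqref{eq:stationary}.
\end{proof}

We say that $Z$ is \emph{$Y$-stationary} if it satisfies \eqref{eq:stationary}.

\subsection{Limits of parameters}

A \emph{scale} is a sequence $t=(t_m)$ in $\Q_p^\times$ with limit $0$. For a scale $t$ and a sequence $\bpi=(\pi_m)$ in $\Irr(G)$, put
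\[
\cA(\bpi,t)=\{Z\in\fg\mid Z=\lim t_mZ_m\text{ for some }Z_m\in\Sigma(\pi_m)\}.
\]
This set may be empty.

\begin{lem}\label{lem:limits}\mbox{}
\begin{enumerate}
\item Every invariant polynomial is constant on $\cA(\bpi,t)$. In particular, $\cA(\bpi,t)$ meets each Cartan subalgebra in a finite set. If $\cA(\bpi,t)$ contains a regular element, then it lies in the $G$-orbit of that element.
\item Let $Y_m\in L$ converge to a regular element $Y$, and let $Z_m\in\Sigma(\pi_m)$ be $Y_m$-stationary. If $t_mZ_m$ converges, then its limit commutes with $Y$. Otherwise $\cA(\bpi,t)$ is empty, and there is a scale $t'$ with $\lim t'_m/t_m=0$ such that $\cA(\bpi,t')$ contains a nonzero semisimple element.
\end{enumerate}
\end{lem}

\begin{proof}
(1) By Lemma \ref{lem:intertwine}, any two elements of $\cA(\bpi,t)$ are limits of sequences which are termwise $G$-conjugate. So every invariant polynomial takes the same value on both. If one is regular, then so is the other, and they are conjugate because $\fg_{\reg}/G$ is Hausdorff.

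(2) If $t_mZ_m$ converges, then $[t_mZ_m,Y_m]$ tends to $0$ by \eqref{eq:stationary}. Otherwise choose $t'_m$ so that $\|t'_mZ_m\|=1$ for almost all $m$. Then $\lim t'_m/t_m=0$. The nonzero element $Z=\lim t'_mZ_m$ commutes with $Y$ by the first case, so it is semisimple. If $\cA(\bpi,t)$ were nonempty, then $\cA(\bpi,t')$ would contain $0$, and $Z$ would be nilpotent by (1). This is impossible.
\end{proof}

Fix $\pi$, and let $Y$ range over a compact set of regular elements of $L$. Then the $Y$-stationary elements of $\Sigma(\pi)$ form a bounded set. Otherwise we could apply Lemma \ref{lem:limits}(2) to the constant sequence $\pi$ and a slowly decreasing scale, whereas $\cA(\bpi,t)$ contains $0$ for a constant sequence. Only finitely many $K$-types have a parameter in a given bounded set. By Lemma \ref{lem:localize}, the expansion of the distribution $\Theta_\pi|_K$ into $K$-types is therefore locally finite on the regular elements of $\exp L$. Hence
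\begin{equation}\label{eq:expansion}
\Theta_\pi(\exp Y)=\sum_\chi[\pi:\chi]\,\chi(1)\,I(X_\chi,Y)\qquad\text{for regular $Y\in L$,}
\end{equation}
where $X_\chi$ is any parameter of $\chi$, and only finitely many terms are nonzero.

\subsection{Frequencies}

Put $U=1+p^3\Z_p$. Every element of $U$ is a square in $\Q_p$. The functions $a\mapsto\psi(a\lambda)$ on $U$, for $\lambda\in\Q_p$, span the locally constant functions. Two of them are proportional if the values of $\lambda$ are congruent modulo $p^{-3}\Z_p$, and are orthogonal otherwise. For $a\in U$, let $\sigma_a$ be the automorphism of $\Q(\mu_{p^\infty})$ raising roots of unity to the power $a$.

\begin{defn}
Let $z\in\Q(\mu_{p^\infty})$. We call $\lambda\in\Q_p$ a \emph{frequency} of $z$ if the function $a\mapsto\sigma_a(z)$ on $U$ has a nonzero component along $a\mapsto\psi(a\lambda)$. The complex modulus of this component, which is constant on $U$, is the \emph{amplitude} of $\lambda$.
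\end{defn}

These notions depend only on the number $z$, so an isomorphism of character tables preserves them. By \eqref{eq:expansion}, for regular $Y\in L$ we have $\Theta_\pi(\exp Y)\in\Q(\mu_{p^\infty})$ and
\[
\sigma_a(\Theta_\pi(\exp Y))=\Theta_\pi(\exp aY).
\]
Lemma \ref{lem:localize} now gives the following.

\begin{lem}\label{lem:frequency}
Let $Y\in L$ be regular. Every frequency of $\Theta_\pi(\exp Y)$ is congruent modulo $p^{-3}\Z_p$ to $\langle Z,Y\rangle$ for some $Y$-stationary element $Z\in\Sigma(\pi)$.
\end{lem}

\subsection{The formula at generic limits}

Fix a Cartan subalgebra $\ft$. We call $X\in\ft$ \emph{generic} if it is regular and distinct weights of $\ft$ in the representation $\Q_p^N$ take distinct values at $X$. For such an $X$, we say that $Y\in\ft$ is \emph{$X$-separating} if it is regular and the numbers $\langle wX,Y\rangle$, for $w\in W(\ft)$, are pairwise distinct. Each of these conditions excludes finitely many proper subspaces.

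\begin{prop}\label{prop:formula}
There is a lattice $L_\ft\subset\ft\cap L$ with the following property. Suppose that $\cA(\bpi,t)$ contains a generic element $X\in\ft$. Then there are real numbers $c_m>0$ such that, for every $X$-separating $Y\in L_\ft$:
\begin{enumerate}
\item there are frequencies $\lambda_m$ of $\Theta_{\pi_m}(\exp Y)$, defined for almost all $m$, with $\lim t_m\lambda_m=\langle X,Y\rangle$;
\item for any such sequence, $\lambda_m$ has amplitude $c_m|D(Y)|^{-1/2}$ for almost all $m$.
\end{enumerate}
\end{prop}

The proof uses the $p$-adic method of stationary phase \cite[Section 1]{Hei85}, in the following form. Let $\Omega\subset\ft_{\reg}$ be compact. If $s\in\Q_p^\times$ is small enough, then for all $Z,Y\in\ft$ with $sZ,Y\in\Omega$ we have
\begin{equation}\label{eq:SP}
I(Z,Y)=c_\ft\,|D(Z)D(Y)|^{-1/2}\sum_{Z_1\in KZ\cap\ft}\gamma(Z_1,Y)\,\psi(\langle Z_1,Y\rangle).
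\end{equation}
Here $c_\ft>0$ depends only on $K$ and $\ft$. The factor $\gamma(Z_1,Y)$, of modulus one, is the Weil index of the quadratic form $u\mapsto\frac12\langle[u,[u,Z_1]],Y\rangle$ on the orthogonal complement of $\ft$. Indeed, the critical points of $k\mapsto\langle kZ,Y\rangle$ on the compact manifold $K/Z_K(\ft)$ are the points with $kZ\in\ft$. The quadratic term at such a point is the form just described, and its determinant is a nonzero constant times $D(Z)D(Y)$.

\begin{proof}[Proof of Proposition \ref{prop:formula}]
Put $\cX=\cA(\bpi,t)\cap\ft$ and $\Sigma_m=\Sigma(\pi_m)\cap\ft$. By Lemma \ref{lem:limits}(1), $\cX$ is contained in $W(\ft)X$, so its elements are generic. Elements of $\ft$ are $Y$-stationary for every $Y\in\ft\cap L$. By Lemma \ref{lem:limits}(2), any sequence taken from the sets $t_m\Sigma_m$ therefore converges to a point of $\cX$. Hence, for almost all $m$, there is a partition
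\[
\Sigma_m=\bigsqcup_{Z\in\cX}\Sigma_m(Z)
\]
in which the sets $t_m\Sigma_m(Z)$ shrink to $Z$. Since the action map $K\times\ft_{\reg}\to\fg$ is open, we also have:
\begin{equation}\label{eq:move}
\begin{gathered}
\text{if $Z_m\in\Sigma(\pi_m)$ and $\lim t_mZ_m=Z\in\cX$,}\\
\text{then $KZ_m$ meets $\Sigma_m(Z)$ for almost all $m$.}
\end{gathered}
\end{equation}

We first show that, for almost all $m$, the diameter of $\Sigma_m(Z)$ is at most a constant $C_\ft$ depending only on $\ft$. Diagonalize $\ft$ over a finite extension of $\Q_p$. A diagonal matrix remains invertible after a perturbation of norm smaller than the absolute value of each diagonal entry. Thus there is a constant $C_1$ such that, for $Z_1\in\ft$ and $u\in L^\perp$, each eigenvalue of $Z_1+u$ lies within $C_1$ of the value of some weight at $Z_1$.

Now let $Z_1,Z_2\in\Sigma_m(Z)$, and let $\rho$ be a weight. By Lemma \ref{lem:intertwine}, there are $u_1,u_2\in L^\perp$ such that $Z_1+u_1$ and $Z_2+u_2$ have the same eigenvalues. By continuity of roots, one of these eigenvalues $\mu$ has $t_m\mu$ close to $\rho(Z)$. As $Z$ is generic, $\mu$ must lie within $C_1$ of both $\rho(Z_1)$ and $\rho(Z_2)$. Hence $|\rho(Z_1-Z_2)|\leq C_1$ for every weight $\rho$, which proves the claim. We set
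\[
L_\ft=\{Y\in\ft\cap L\mid\|Y\|\leq C_\ft^{-1}\}.
\]

For each $K$-type $\chi$ of $\pi_m$ having a parameter in $\Sigma_m$, choose $X_\chi\in\Sigma_m$. Let $Y\in L_\ft$ be regular. For almost all $m$, no other $K$-type contributes to \eqref{eq:expansion} at any point $aY$ with $a\in U$. Indeed, a contributing $K$-type has a $Y$-stationary parameter by Lemma \ref{lem:localize}, and Lemma \ref{lem:limits}(2) and \eqref{eq:move} apply to any sequence of such parameters.

We evaluate the remaining terms by \eqref{eq:SP}. For almost all $m$, the following three quantities are independent of $Z_1\in\Sigma_m(Z)$:
\begin{itemize}
\item $|D(Z_1)|$, because $t_mZ_1$ is close to the regular element $Z$;
\item $\gamma(Z_1,aY)$, because nearby nondegenerate quadratic forms are isometric; this factor is also independent of $a\in U$, since $a$ is a square;
\item $\psi(a\langle Z_1,Y\rangle)$, by the choice of $L_\ft$.
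\end{itemize}
Choose $Z_m\in\Sigma_m(Z)$, which is possible by \eqref{eq:move}. For almost all $m$ and all $a\in U$, we obtain
\begin{equation}\label{eq:formula}
\Theta_{\pi_m}(\exp aY)=|D(Y)|^{-1/2}\sum_{Z\in\cX}c_m(Z)\,\gamma(Z_m,Y)\,\psi(a\langle Z_m,Y\rangle),
\end{equation}
where
\[
c_m(Z)=c_\ft\,|D(Z_m)|^{-1/2}\sum_\chi[\pi_m:\chi]\,\chi(1)\,\#\bigl(KX_\chi\cap\Sigma_m(Z)\bigr).
\]
This coefficient does not depend on $Y$. It is positive: if $\chi$ is a $K$-type with parameter $Z_m$, then $KX_\chi$ meets $Z_m+L^\perp$, and hence meets $\Sigma_m(Z)$ by \eqref{eq:move}.

Finally, suppose that $Y$ is $X$-separating. Then the limits $\lim t_m\langle Z_m,Y\rangle=\langle Z,Y\rangle$ are pairwise distinct. So the terms of \eqref{eq:formula} have distinct frequencies modulo $p^{-3}\Z_p$ for almost all $m$. Both assertions follow with $c_m=c_m(X)$.
\end{proof}

\section{Recovering Cartan subalgebras}

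In this section we prove Theorem \ref{thm:C}. Fix $(\alpha,\beta)$ and $\ft$, and choose representatives for the finitely many conjugacy classes of Cartan subalgebras of $\fg'$.

On a Cartan subalgebra, the largest absolute value of an eigenvalue is a norm. Since $\beta$ is continuous at $1$, there is therefore a $W(\ft)$-stable lattice $\cL\subset L_\ft$ with the following property. For regular $Y\in\cL$, the class $\beta(\exp Y)$ is represented by $\exp Y'$, where $Y'$ lies in one of the chosen subalgebras $\ft'$ and $W(\ft')Y'\subset L_{\ft'}$. We say that such a $Y'$ \emph{corresponds} to $Y$. Near each point of $\cL_{\reg}$, this correspondence is given by a homeomorphism onto an open subset of some $\ft'_{\reg}$.

For each generic $X\in\ft$, choose representations $\pi_m$ with $p^{-m}X\in\Sigma(\pi_m)$. Put $t_m=p^m$, so that Proposition \ref{prop:formula} applies to $X$.

Suppose that the residue characteristic $p'$ of the second field were different from $p$. Then, for regular $Y\in\cL$, the numbers $\Theta_{\pi_m}(\exp Y)$ would lie in $\Q(\mu_{p^\infty})\cap\Q(\mu_{p'^\infty})=\Q$. All their frequencies would lie in $p^{-3}\Z_p$, contradicting Proposition \ref{prop:formula}(1) when $\langle X,Y\rangle\neq0$. Hence $p'=p$. We put
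\[
\bpi'=(\alpha(\pi_m))_m,\qquad\cA'(X)=\cA(\bpi',t)\subset\fg'.
\]

\begin{lem}\label{lem:pairing}
Let $X\in\ft$ be generic, let $Y\in\cL$ be $X$-separating, and let $Y'\in\ft'$ correspond to $Y$. Then $\langle X,Y\rangle=\langle Z,Y'\rangle$ for some $Z$ in the finite set $\cA'(X)\cap\ft'$.
\end{lem}

\begin{proof}
By Proposition \ref{prop:formula}, the numbers $\Theta_{\pi_m}(\exp Y)=\Theta_{\alpha(\pi_m)}(\exp Y')$ have frequencies $\lambda_m$ with $\lim t_m\lambda_m=\langle X,Y\rangle$. By Lemma \ref{lem:frequency}, there are $Y'$-stationary elements $Z_m\in\Sigma(\alpha(\pi_m))$ with
\[
\lambda_m\equiv\langle Z_m,Y'\rangle\pmod{p^{-3}\Z_p}.
\]
If $t_mZ_m$ converges, then its limit lies in $\ft'$ by Lemma \ref{lem:limits}(2), and we are done.

Suppose that it does not converge for some pair $(Y,Y')$. Then there is a scale $t'$ with $\lim t'_m/t_m=0$ such that $\cA(\bpi',t')$ contains a nonzero semisimple element. In particular, $0\notin\cA(\bpi',t')$ by Lemma \ref{lem:limits}(1). Now repeat the argument above for an arbitrary pair $(Y,Y')$ as in the statement. By Lemma \ref{lem:limits}(2), the sequence $t'_mZ_m$ converges to some $Z\in\cA(\bpi',t')\cap\ft'$, and
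\[
\langle Z,Y'\rangle=\lim t'_m\lambda_m=0.
\]
Thus all elements corresponding to $X$-separating elements of $\cL$ lie in finitely many hyperplanes of the chosen Cartan subalgebras. This contradicts the fact that the correspondence is a local homeomorphism.
\end{proof}

A \emph{chart} is a linear isomorphism $\Phi$ from $\ft$ onto one of the chosen subalgebras $\ft'$, such that $\Phi Y$ corresponds to $Y$ for all $Y$ in a nonempty open subset of $\cL_{\reg}$. We call such a subset a \emph{domain} of $\Phi$. Define $\Phi^\vee\colon\ft\to\ft'$ by $\langle\Phi^\vee X,\Phi Y\rangle=\langle X,Y\rangle$.

\begin{lem}\label{lem:charts}\mbox{}
\begin{enumerate}
\item The union of the domains of all charts is dense in $\cL$.
\item If $\Phi$ is a chart and $X$ is generic, then $\Phi^\vee X\in\cA'(X)$.
\item Any two charts have the same target $\ft'$ and differ by an element of $W(\ft')$.
\end{enumerate}
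\end{lem}

\begin{proof}
(1) Choose a basis $X_1,\dots,X_r$ of $\ft$ consisting of generic elements. Every nonempty open subset of $\cL$ contains a nonempty open set $\Omega$ whose elements are $X_i$-separating for all $i$, and on which the correspondence is given by a homeomorphism $b$ onto an open subset of some $\ft'$. By Lemma \ref{lem:pairing}, $\Omega$ is covered by the finitely many closed subsets
\[
\{Y\in\Omega\mid\langle X_i,Y\rangle=\langle Z_i,b(Y)\rangle\text{ for all $i$}\},\qquad Z_i\in\cA'(X_i)\cap\ft'.
\]
One of them has nonempty interior. On this interior we have $Y=\Psi(b(Y))$ for a linear map $\Psi\colon\ft'\to\ft$. Since $\Psi$ restricts to a homeomorphism between nonempty open sets, it is bijective, and $\Psi^{-1}$ is a chart.

(2) By Lemma \ref{lem:pairing}, a nonempty open subset of $\ft$ is covered by the finitely many subspaces $\{Y\mid\langle\Phi^\vee X-Z,\Phi Y\rangle=0\}$, where $Z\in\cA'(X)\cap\ft'$. One of them must be all of $\ft$.

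(3) Let $\Phi_1,\Phi_2$ be charts. If $X$ is generic and $\Phi_1^\vee X$ is regular, then $\Phi_1^\vee X$ and $\Phi_2^\vee X$ are $G'$-conjugate, by (2) and Lemma \ref{lem:limits}(1). So the targets agree, and $\Phi_2^\vee X\in W(\ft')\Phi_1^\vee X$ for all $X$ in a nonempty open set. As in (2), it follows that $\Phi_2^\vee=w\Phi_1^\vee$ for a single $w\in W(\ft')$. Since $w$ preserves the form, $\Phi_2=w\Phi_1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:C}]
Fix a chart $\Phi\colon\ft\to\ft'$. By Lemma \ref{lem:charts}, $\Phi Y$ corresponds to $Y$ for a dense set of $Y\in\cL$. Let $Y\in\cL_{\reg}$ be arbitrary, and let $Y'$ correspond to it. By continuity, $\Phi Y$ and $Y'$ are limits of termwise conjugate sequences. Hence $\Phi Y$ is regular and conjugate to $Y'$. This proves (a).

If $w\in W(\ft)$, then $\Phi w$ is a chart, so $\Phi w\Phi^{-1}\in W(\ft')$ by Lemma \ref{lem:charts}(3). Conversely, let $w'\in W(\ft')$. For all $Y$ in a nonempty open set, both $Y$ and $\Phi^{-1}w'\Phi Y$ lie in $\cL_{\reg}$, and their exponentials have the same image under $\beta$. Since $\beta$ is injective, these two elements are $W(\ft)$-conjugate. Therefore $\Phi^{-1}w'\Phi\in W(\ft)$, which proves (b).

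Choose $X$ such that both $X$ and $X'=\Phi^\vee X$ are generic. We have $X'\in\cA'(X)$, so Proposition \ref{prop:formula} applies on both sides. If $Y\in\cL$ is $X$-separating, then $\Phi Y$ is $X'$-separating by (b), and $\langle X',\Phi Y\rangle=\langle X,Y\rangle$. Computing the amplitude of the same frequency in two ways gives
\[
c_m|D(Y)|^{-1/2}=c'_m|D'(\Phi Y)|^{-1/2}\qquad\text{for almost all $m$.}
\]
For any two such elements $Y$ we can use a common $m$. Thus $|D'(\Phi Y)|=c|D(Y)|$ on a dense subset of $\cL$, and so on all of $\cL$. Replacing $Y$ by $pY$ shows that the homogeneous polynomials $D$ and $D'$ have the same degree. Hence the identity holds on $\ft$, which proves (c).
\end{proof}

\part{Additive Galois modules}\label{part:Galois}

\section{Recovering multiplication}

\subsection{Endomorphisms of rings of integers}

We use two classical results. The first is Ax's inequality \cite{Ax70}, whose constant $p/(p-1)^2$ is at most $2$:
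\begin{equation}\label{eq:Ax}
\begin{gathered}
\text{if $M/\Q_p$ is finite, $x\in\C_p$, and $v(gx-x)\geq s$ for all $g\in\Gamma_M$,}\\
\text{then $v(x-y)\geq s-2$ for some $y\in M$.}
\end{gathered}
\end{equation}
For the second, let $\kappa\colon\Gamma_F\to\cO_F^\times$ be a Lubin--Tate character. It is surjective, it cuts out a totally ramified extension, and its composite with the reciprocity map is $u\mapsto u^{\pm1}$ on $\cO_F^\times$. Let $\widetilde F$ be the Galois closure of $F$ over $\Q_p$. By Tate's theorem (\cite{Tat67}; see \cite[Chapter III, Appendix A.5]{Ser68}), for each embedding $\tau\colon F\to\C_p$ other than the inclusion, there is $x_\tau\in\C_p^\times$ such that
\[
\tau(\kappa(g))=g(x_\tau)/x_\tau\qquad\text{for all $g\in\Gamma_{\widetilde F}$.}
\]

For $a\in F$, define a homomorphism $\eta_a\colon\Gamma_F\to\Q_p$ by $\eta_a=\Tr_{F/\Q_p}(a\log\kappa)$.

\begin{lem}\label{lem:period}
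Let $\xi\in\cO_F$. There is $a\in F$ such that:
\begin{enumerate}
\item $\eta_a$ and $\eta_{\xi a}$ take values in $\Z_p$;
\item $\Tr_{F/\Q_p}(a\cO_F)\supset p\Z_p$;
\item there is $b_\infty\in\C_p$ with $gb_\infty-b_\infty=\eta_{\xi a}(g)-\xi\,\eta_a(g)$ for all $g\in\Gamma_F$.
\end{enumerate}
\end{lem}

\begin{proof}
Put $d=[F:\Q_p]$. The lattice $\log\cO_F^\times$ contains $p^2\cO_F$ with index less than $p^{2d}$. Let $J_1\subset J$ be the duals of these two lattices under the trace form. The group
\[
\{a\in J\mid a\in J_1\text{ and }\xi a\in J_1\}
\]
has index less than $p^{4d}$ in $J$, so it contains an element $a\notin p^4J$. Then (1) holds, and $\Tr_{F/\Q_p}(p^2a\cO_F)\not\subset p^4\Z_p$, which gives (2).

Assertion (3) holds for every $a$. Indeed, taking Iwasawa logarithms in Tate's theorem shows that
\[
\eta_a-a\log\kappa=\sum_{\tau\neq\mathrm{id}}\tau(a)\log(\tau\circ\kappa)
\]
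is a coboundary of $\Gamma_{\widetilde F}$ with values in $\C_p$. The same is true with $\xi a$ in place of $a$. Hence the cocycle $\eta_{\xi a}-\xi\eta_a$ of $\Gamma_F$ is a coboundary on a normal subgroup of finite index. Since $\C_p$ has characteristic zero, it is a coboundary on $\Gamma_F$.
\end{proof}

Choose $\xi$ with $\cO_F=\Z_p[\xi]$ \cite[Chapter III, Section 6]{Ser79}, and choose $a$ as in Lemma \ref{lem:period}. Put $m=k+9$. Let $M/F$ be the cyclic extension cut out by $\eta_a$ modulo $p^m$. Let $E/F$ be the extension cut out by the pair $(\eta_a,\eta_{\xi a})$ modulo $p^m$. Then $E/F$ is abelian and totally ramified, it contains $M$, and its degree divides $p^{2m}=p^{2k+18}$.

\begin{lem}\label{lem:trace}
We have $\Tr_{M/F}(\cO_M)\subset p^{m-5}\cO_F$.
\end{lem}

\begin{proof}
For $j\in\Z/p^m\Z$, put $\theta_j=\psi(p^{-m}j\eta_a)$, with the convention $v(0)=m$. Each character of $\Gal(M/F)$ occurs equally often among the $\theta_j$. Put $r=m-2-v(j)$. If $r\geq2$, then $\log(1+p^r\cO_F)=p^r\cO_F$, and Lemma \ref{lem:period}(2) shows that $\theta_j$ is nontrivial on $1+p^r\cO_F$. So in all cases the conductor of $\theta_j$ has valuation at least $m-4-v(j)$.

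The average of $v(j)$ is $\sum_{i=1}^mp^{-i}\leq1$. By the conductor--discriminant formula, the valuation of the different of $M/F$ is the average of the valuations of these conductors, so it is at least $m-5$. Thus $p^{5-m}\cO_M$ lies in the inverse different.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:D}]
The group $\Gamma_E$ moves $b_\infty$ by elements of $p^m\cO_F$. By \eqref{eq:Ax}, there is $b\in E$ with $v(b-b_\infty)\geq m-2$. Then
\[
gb-b\equiv\eta_{\xi a}(g)-\xi\,\eta_a(g)\pmod{p^{m-2}\cO_E}\qquad\text{for all $g\in\Gamma_F$.}
\]
Extend $A$ linearly to $E$. It preserves $\cO_F$ because it commutes with the Galois action. For $y\in\cO_F$, put
\[
b_1=A(yb)-A(y)\,b,\qquad x=\xi A(y)-A(\xi y)\in\cO_F.
\]
Since $\eta_a$ and $\eta_{\xi a}$ take values in $\Z_p$, we have
\[
gb_1-b_1=A\bigl(y(gb-b)\bigr)-A(y)(gb-b)\equiv x\,\eta_a(g)\pmod{p^{m-2}\cO_E}.
\]
In particular, $v(gb_1-b_1)\geq m-2$ for $g\in\Gamma_M$. A second application of \eqref{eq:Ax} gives $b_2\in M$ with
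\[
gb_2-b_2\equiv x\,\eta_a(g)\pmod{p^{m-4}\cO_M}\qquad\text{for all $g\in\Gamma_F$.}
\]
Choose $g$ such that $\eta_a(g)$ generates the image of $\eta_a$. This image contains $p^3\Z_p$ by Lemma \ref{lem:period}(2), so $[M:F]\,\eta_a(g)$ has valuation $m$. Taking traces from $M$ to $F$ and using Lemma \ref{lem:trace}, we get
\[
p^mx\in p^{m-4}\Tr_{M/F}(\cO_M)\subset p^{2m-9}\cO_F.
\]
Hence $x\in p^k\cO_F$. In other words, $A|_{\cO_F}$ commutes with multiplication by $\xi$ modulo $p^k$. As $\cO_F=\Z_p[\xi]$, the theorem follows.
\end{proof}

\subsection{From truncated rings to fields}

The second part of the next lemma is a standard consequence of Krasner's lemma. We include a proof because we need an explicit bound.

\begin{lem}\label{lem:truncation}
Let $F,F'$ be finite extensions of $\Q_p$, and let $k\geq2$. Suppose that there are ring homomorphisms $\cO_{F'}\to\cO_F/p^k\cO_F$ and $\cO_F\to\cO_{F'}/p^k\cO_{F'}$.
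\begin{enumerate}
\item The rings $\cO_F/p^k\cO_F$ and $\cO_{F'}/p^k\cO_{F'}$ are isomorphic.
\item If $k\geq v(e)+3$, where $e$ is the ramification index of $F/\Q_p$, then $F\cong F'$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) The first homomorphism embeds the residue field of $F'$ into that of $F$. It sends a uniformizer to an element of valuation $1/e'$, where $e'$ is the ramification index of $F'/\Q_p$, so $e'$ divides $e$. By symmetry, the residue degrees and the ramification indices agree. Hence this homomorphism is surjective, and it induces an isomorphism by counting.

(2) Write $F'=F_0(\varpi)$, where $F_0/\Q_p$ is unramified and $\varpi$ is a root of an Eisenstein polynomial $f=\sum a_iT^i$ of degree $e$ over $F_0$. By Hensel's lemma, the first homomorphism lifts on $\cO_{F_0}$ to an embedding $F_0\subset F$. We obtain $x\in\cO_F$ with $v(f(x))\geq k$. We may assume that $\varpi$ is a root of $f$ nearest to $x$. Then $v(x-\varpi_1)\leq v(\varpi-\varpi_1)$ for every other root $\varpi_1$, and therefore
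\[
v(x-\varpi)\geq k-v(f'(\varpi))\geq k-v(e\varpi^{e-1})\geq2+1/e.
\]
Here we used that the nonzero terms $ia_i\varpi^{i}$ have distinct valuations.

Now write $f(\varpi(1+T))=\sum_{j\geq1}h_jT^j$, where $h_j=\sum_i\binom ija_i\varpi^i$. The same remark and the identity $j\binom ij=i\binom{i-1}{j-1}$ give
\[
v(h_j)\geq v(h_1)-v(j)\geq v(h_1)-(j-1).
\]
So the nonzero roots of this polynomial have valuation at most $1$, that is, $v(\varpi-\varpi_1)\leq1+1/e$. By Krasner's lemma, $\varpi\in F_0(x)\subset F$. Since the degrees agree, $F\cong F'$.
\end{proof}

\part{Fields distinguished by their character tables}\label{part:fields}

\section{Characterization of the base field}

\subsection{Transport of scalars}

Let $G$ and $G'$ be groups over $F$ and $F'$ with isomorphic character tables, and let $\Phi\colon\ft\to\ft'$ be as in Theorem \ref{thm:C}. The space $\ft'$ is a vector space over $F'$. For $a\in F'$, put
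\[
A_a=\Phi^{-1}\circ a\circ\Phi\colon\ft\to\ft.
\]
Since $W(\ft')$ acts $F'$-linearly, Theorem \ref{thm:C}(b) shows that $A_a$ commutes with $W(\ft)$. For a subgroup $H\subset W(\ft)$, let $D_H$ be the product of the roots which vanish on the fixed subspace $\ft^H$.

\begin{lem}\label{lem:partial}
For $u\in\cO_{F'}^\times$ and $Y\in\ft$, we have $|D_H(A_uY)|=|D_H(Y)|$.
\end{lem}

\begin{proof}
Multiplication by $u$ preserves $|D'|$, so $A_u$ preserves $|D|$ by Theorem \ref{thm:C}(c). It also preserves $\ft^H$. Choose $Y_0\in\ft^H$ such that the only roots vanishing at $Y_0$ or at $A_uY_0$ are those vanishing on $\ft^H$. For small $Y$, the quantities $|D(Y_0+Y)|$ and $|D(A_uY_0+A_uY)|$ are then positive constant multiples of $|D_H(Y)|$ and $|D_H(A_uY)|$. Hence $|D_H\circ A_u|=c|D_H|$ near $0$ for some $c>0$, and everywhere by homogeneity. The map $A_u$ carries some lattice onto itself. Comparing the maxima of the two sides on this lattice gives $c=1$.
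\end{proof}

\begin{prop}\label{prop:transport}
Let $E/F$ be as in Theorem \ref{thm:D}, and let $\Gamma=\Gal(E/F)$ act on $\ft$ through $W(\ft)$. Let $V\subset\ft$ be a subspace stable under $\Gamma$ and under all $A_a$. Suppose that there is a $\Q_p[\Gamma]$-linear isomorphism $V\cong E$ under which each $A_u$, for $u\in\cO_{F'}^\times$, preserves $|\cdot|$. Then there is a ring homomorphism $\cO_{F'}\to\cO_F/p^k\cO_F$.
\end{prop}

\begin{proof}
The ring $\cO_{F'}$ is additively generated by its units. So it acts on $\cO_E$ by the operators $A_a$, and this action commutes with $\Gamma$. By Theorem \ref{thm:D},
\[
A_{ab}(1)=A_a(A_b(1))\equiv A_a(1)A_b(1)\pmod{p^k\cO_F}.
\]
Thus $a\mapsto A_a(1)$ gives the required homomorphism.
\end{proof}

\subsection{Split groups}

\begin{proof}[Proof of Theorem \ref{thm:A}]
By Theorem \ref{thm:C}, the field $F'$ has residue characteristic $p$. Let $k\geq2$ and $n\geq2p^{2k+18}$. Let $E/F$ be as in Theorem \ref{thm:D}, and put $r=[E:F]$, so that $2r\leq n$. Then $G$ has a Levi subgroup of type $A_{2r-1}$, whose derived group is a central quotient of $\SL_{2r}$. Let $\mathfrak z$ be the center of the Lie algebra of this Levi subgroup. Identifying $F^{2r}$ with $E\oplus E$, we obtain a Cartan subalgebra
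\[
\ft=\mathfrak z\oplus\{(x,y)\in E\times E\mid\Tr_{E/F}(x+y)=0\}
\]
of $\fg$. For $\sigma\in\Gal(E/F)$, the automorphism $(\sigma,\sigma)$ of $E\oplus E$ has determinant one. So does $(z_1,z_2)\mapsto(z_2,-z_1)$. These automorphisms give elements of $W(\ft)$ which fix $\mathfrak z$ and act by
\[
\sigma(x,y)=(\sigma x,\sigma y),\qquad s(x,y)=(y,x).
\]

Let $V=\{(x,-x)\mid x\in E\}\cong E$. This is the $(-1)$-eigenspace of $s$, so it is stable under all $A_a$. A root vanishing on $\ft^s$ vanishes on $\mathfrak z$, so it is a root of the Levi subgroup. The roots of this kind are $\pm\tau(x-y)$, where $\tau$ runs over the embeddings $E\to\C_p$. Therefore
\[
|D_{\langle s\rangle}(x,-x)|=|2x|^{2[E:\Q_p]}.
\]
By Lemma \ref{lem:partial}, each $A_u$ is an isometry of $E$. Proposition \ref{prop:transport} gives a ring homomorphism $\cO_{F'}\to\cO_F/p^k\cO_F$.

To reverse the roles of the two groups, apply Theorem \ref{thm:C}(b) to a split Cartan subalgebra of $\fg$. It shows that the absolute Weyl group of $G$ embeds into that of $G'$. By symmetry, the two Weyl groups are isomorphic. As $n\geq10$, our hypothesis implies that they have an alternating composition factor of some degree $l\geq n$. Hence $G'$ has a simple factor of type $A_{l-1}$, $B_l$, $C_l$ or $D_l$, and so it has a Levi subgroup of type $A_{n-1}$. The argument above now gives a ring homomorphism $\cO_F\to\cO_{F'}/p^k\cO_{F'}$.

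Assertion (1) follows from Lemma \ref{lem:truncation}(1). Assertion (2) follows from Lemma \ref{lem:truncation}(2) with $k=v(e_p)+3$, for which $2p^{2k+18}=2p^{24}e_p^2$.
\end{proof}

\subsection{Discrete series}

Let $\Delta$ and $\Delta'$ be central division algebras of dimension $n^2$ over $F$ and $F'$. The regular classes of $\Delta^\times$ are naturally identified with the regular elliptic classes of $\GL_n(F)$. The Jacquet--Langlands correspondence \cite{Rog83,DKV84} is a bijection from the essentially square-integrable representations of $\GL_n(F)$ onto $\Irr(\Delta^\times)$, and it multiplies characters on these classes by $(-1)^{n-1}$. The hypothesis of Theorem \ref{thm:B} therefore gives a bijection $\alpha\colon\Irr(\Delta^\times)\to\Irr(\Delta'^\times)$ and a bijection $\beta$ between regular classes which preserve character values.

\begin{lem}\label{lem:automatic}
The pair $(\alpha,\beta)$ extends to an isomorphism of character tables in the sense of Definition \ref{def:table}.
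\end{lem}

\begin{proof}
Since $\Delta^\times/F^\times$ is compact, the space of all conjugacy classes of $\Delta^\times$ is locally compact and Hausdorff, and irreducible representations are finite-dimensional. Their characters are continuous and separate the classes. They include the absolute value of the reduced norm and its inverse, which together form a proper map. Thus the characters embed the space of classes as a closed subset of $\C^{\Irr(\Delta^\times)}$, in which the regular classes are dense. The same holds for $\Delta'^\times$. Hence $\beta$ extends to a homeomorphism between the spaces of all classes, and the extension still preserves character values.

In particular, every irreducible character of $\Delta'^\times$ is positive at $\beta(1)$. In a finite group, $\sum_\chi\chi(1)\chi(g)=0$ whenever $g\neq1$. Since the finite quotients of $\Delta'^\times$ by open normal subgroups separate points, we conclude that $\beta(1)=1$.
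\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:B}]
By Lemma \ref{lem:automatic}, Theorem \ref{thm:C} applies to $\Delta^\times$ and $\Delta'^\times$. Suppose that $k\geq2$ and that $2p^{2k+18}$ divides $n$. Let $E/F$ be as in Theorem \ref{thm:D}, with Galois group $\Gamma$. Let $E_1$ be the compositum of $E$ with the unramified extension of $F$ of degree $n/[E:F]$. Since $E/F$ is totally ramified, $E_1$ has degree $n$ over $F$, and so it embeds in $\Delta$ as a Cartan subalgebra $\ft$. By the Skolem--Noether theorem,
\[
W(\ft)=\Gal(E_1/F)=\Gamma\times H,
\]
where $H$ is cyclic of even order. Let $H_1\subset H$ be the subgroup of index two.

Let $V$ be the subspace on which $H$ acts through its character of order two. It is stable under all $A_a$. We have $V=E\delta$, where $\delta$ is a nonzero element of trace zero in the unramified quadratic extension of $F$. Multiplication by $\delta$ identifies $E$ with $V$, compatibly with $\Gamma$.

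The roots of $\ft$ are the functions $Y\mapsto\tau(\sigma Y-Y)$, where $\sigma\neq1$ lies in $\Gal(E_1/F)$ and $\tau\colon E_1\to\C_p$ is an embedding. Hence the polynomial $D_H/D_{H_1}$ satisfies
\[
|(D_H/D_{H_1})(Y)|=\prod_{h\in H\smallsetminus H_1}|hY-Y|^{[E_1:\Q_p]}.
\]
By Lemma \ref{lem:partial} and continuity, this function is invariant under each $A_u$. On $V$ it is a positive power of $|2Y|$, so each $A_u$ is an isometry of $V$. Proposition \ref{prop:transport} gives a ring homomorphism $\cO_{F'}\to\cO_F/p^k\cO_F$. The hypotheses are symmetric in $F$ and $F'$, so there is also a homomorphism in the other direction. Both assertions now follow from Lemma \ref{lem:truncation}, as in the proof of Theorem \ref{thm:A}.
\end{proof}

\end{document}
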